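\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fB}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Bernoulli models with long-range hopping]{Edge localization for Anderson--Bernoulli models with long-range hopping in every dimension}
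\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization and strong dynamical localization near the spectral edge for alloy-type Anderson--Bernoulli models on $\Z^d$ with an arbitrary exponentially decaying hopping. This removes the non-degeneracy hypothesis from a theorem of Liu, Shi and Zhang. We then remove the tail of the single-site profile. For the pure Bernoulli potential the same conclusions hold, in every dimension, for every hopping with a rational symbol and for almost every exponentially decaying hopping. Here ``almost every'' cannot be replaced by ``every'': for a Baire generic hopping close to the Laplacian, strong dynamical localization fails in each neighborhood of the edge. The main tool is an adaptive distributional inequality which needs only a one-dimensional amount of unique continuation.
\end{abstract}

\maketitle
\tableofcontents

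\section{Introduction and main results}

Random Schr\"odinger operators on $\Z^d$ are expected to be localized near their spectral edges, whatever the law of the potential. For regular laws this is proved by multi-scale analysis (MSA) \cite{FS83} or by fractional moments \cite{AM93}. Both methods start by averaging over a single random variable, and this is not possible for Bernoulli variables. For the Laplacian on $\Z$, transfer matrices provide a substitute \cite{CKM87}.

In higher dimensions the first result is due to Bourgain \cite{Bou04}, who treated the alloy-type potential $\sum_m2^{-|x-m|}\omega_m$. The tail of the profile forces each variable to move each eigenvalue by a quantified amount, and Sperner's lemma then produces a Wegner estimate during the induction. In the continuum, Bourgain and Kenig \cite{BK05} replaced the tail by unique continuation; see also \cite{AGKW09,GK13}. The pure Bernoulli model on the lattice was settled by Ding and Smart \cite{DS20} for $d=2$, by Li and Zhang \cite{LZ22} for $d=3$, and recently by Li, Liu and Zhang \cite{LLZ26} in all dimensions. These three papers concern the Laplacian. Each rests on a theorem saying that a solution is not too small at many more than $R^{d/2}$ sites of a cube of side $R$. Other approaches to discrete disorder appear in \cite{Imb21,LSZ26a}.

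Much less is known for long-range hopping. Liu, Shi and Zhang \cite{LSZ25} extended Bourgain's theorem to exponentially decaying hoppings whose symbol has finitely many maxima, all non-degenerate. In \cite{LSZ26b} they treated the pure Bernoulli potential for $d=1$ and rational symbols. They left higher dimensions and more general symbols as open problems.

In this paper we remove the condition on the maxima, and we prove localization for the pure Bernoulli potential in all dimensions for all rational symbols and for almost all others. We also show that the strong form of localization is false for some exponentially decaying hoppings.

\subsection{Main results}
Write $|n|=\max_i|n_i|$. On $\ell^2(\Z^d)$, $d\ge1$, consider
\[
H=H(\omega)=T+V_\omega,\qquad V_\omega(x)=\sum_{m\in\Z^d}u(x-m)\,\omega_m .
\]
We always assume the following.
\begin{itemize}
\item[\textbf{(H1)}] $T$ is the convolution with a kernel satisfying $T(-n)=\overline{T(n)}$ and $|T(n)|\le C_0e^{-c_0|n|}$, where $0<c_0\le1$. The symbol $\widehat T(\theta)=\sum_nT(n)e^{2\pi in\cdot\theta}$ is not constant.
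\item[\textbf{(H2)}] The $\omega_m$ are i.i.d., and their law $\mu$ has compact support with end points $\omega_-<\omega_+$.
\end{itemize}
We consider two kinds of profile:
\[
\text{the \emph{alloy case} }\ C_1^{-1}e^{-C_1|n|}\le u(n)\le C_0e^{-c_0|n|},\qquad \text{the \emph{on-site case} }\ u=\delta_0 .
\]
Almost surely the top of the spectrum is
\[
E^*=M+\omega_+\sum_nu(n),\qquad M=\max\widehat T .
\]
The bottom is treated by passing to $-H$. Put $\cL(R)=(\log R)^2/\log\log R$. We say that $H$ is \emph{localized at the edge} if there are $\delta,c>0$ such that, with $I=[E^*-\delta,E^*]$, the following two statements hold.
\begin{itemize}
\item[\textbf{(AL)}] Almost surely $H$ has pure point spectrum in $I$, and every eigenfunction with eigenvalue in $I$ satisfies $|\psi(x)|\le C_\psi e^{-c|x|}$.
\item[\textbf{(DL)}] For all large $|x|$,
\[
\E\sup_{|f|\le1}\big|\langle\delta_x,f(H)\one_I(H)\delta_0\rangle\big|\le e^{-c\cL(|x|)},
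\]
where the supremum is over Borel functions.
\end{itemize}
In particular, (DL) implies
\begin{equation}\label{moments}
\E\sup_{t\in\R}\big\|(1+|x|)^{q}e^{-itH}\one_I(H)\delta_0\big\|^s<\infty\qquad\text{for all }q,s>0 .
\end{equation}

\begin{thm}\label{alloy}
In the alloy case, $H$ is localized at the edge for every $T$ and every $\mu$.
\end{thm}

\begin{rmk}
The main theorem of \cite{LSZ25} is (AL) for $u(n)=2^{-|n|}$ and $\omega_m=\pm\lambda$, under the further hypothesis
\begin{equation}\label{nondeg}
M-\widehat T(\theta)\ge c\min_{1\le j\le J}\|\theta-\theta_j\|_{\mathbb T^d}^2 ,
\end{equation}
where $\theta_1,\dots,\theta_J$ are the maxima. Theorem \ref{alloy} allows flat maxima and continua of maxima, such as those of $-(\cos2\pi\theta_1+\cos2\pi\theta_2)^2$.
\end{rmk}

We say that $T$ is \emph{rational} if $QT=P$ for two convolutions $P$ and $Q\ne0$ with finitely supported kernels. Examples are $T(n)=e^{-c|n|}$ and $T(n)=e^{-c(|n_1|+\dots+|n_d|)}$.

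\begin{thm}\label{onsite}
In the on-site case, $H$ is localized at the edge in each of the following situations.
\begin{enumerate}
\item[(i)] $T$ has finite range, and $\mu$ is arbitrary.
\item[(ii)] $T$ is rational, and $\mu$ has finite support.
\item[(iii)] $T$ is typical in the following sense, and $\mu$ is arbitrary. Let $T_0$ be any self-adjoint exponentially decaying kernel, and let $\varkappa,c_*>0$. Put
\[
T(n)=T_0(n)+\varkappa e^{-c_*|n|}\xi_n ,
\]
where the $\xi_n=\xi_{-n}$ are real standard Gaussian variables, independent apart from this symmetry. Then for almost every $\xi$ the conclusion holds for all $\mu$.
\end{enumerate}
\end{thm}

\begin{rmk}
In (iii) the sequence $\xi$ is frozen, so $T$ is a fixed translation invariant operator and the only disorder is $\omega$. For $d=1$, the statement (AL) in (ii) for Bernoulli variables is the main theorem of \cite{LSZ26b}. For the Laplacian, (i) gives a different proof of the theorem of \cite{LLZ26}. There \eqref{moments} is obtained for $s$ small depending on $q$, while here it holds for all $q$ and $s$.
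\end{rmk}

One would like Theorem \ref{onsite} to hold for every $T$, as Theorem \ref{alloy} does. This is false. Let $\Delta$ be the nearest neighbor hopping, with symbol $2\sum_i\cos2\pi\theta_i$.

\begin{thm}\label{counter}
Let $u=\delta_0$ and $\supp\mu=\{0,\lambda\}$ with $\lambda>0$. There are $c>0$ and an open ball $\cO$ around $\Delta$ in the space $\fB$ of real even kernels with norm $\|T\|_{\fB}=\sum_ne^{c|n|}|T(n)|$ with the following properties. Every $T\in\cO$ satisfies \textup{(H1)} and \eqref{nondeg}. For every positive increasing function $\Phi$ tending to infinity, there is a dense $G_\delta$ set of $T\in\cO$ such that, for every $\delta>0$,
\[
\limsup_{|x|\to\infty}\ \Phi(|x|)\ \E\sup_{t\in\R}\big|\langle\delta_x,e^{-itH}\one_{[E^*-\delta,E^*]}(H)\delta_0\rangle\big|=\infty .
\]
\end{thm}

\begin{rmk}
Taking $\Phi(r)=\log(2+r)$, we see that \eqref{moments} fails for all $q,s>0$ in every neighborhood of the edge. We do not decide whether (AL) alone holds for every $T$ in the on-site case.
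\end{rmk}

Theorems \ref{alloy} and \ref{onsite} are deduced from a Green's function estimate. Let $\Lambda_D(x)=\{y\in\Z^d:|y-x|\le D\}$ and $\Lambda_D=\Lambda_D(0)$. For an integer $D$ we identify $\Lambda_D$ with the torus $\cT_D=\Z^d/(2D+1)\Z^d$, and we write $\dist$ for the distance on $\cT_D$. Let $\omega^D$ be the periodic extension of $\omega|_{\Lambda_D}$. Let $H_D$ be the restriction of $H(\omega^D)$ to periodic functions, and put $G_D=(H_D-E)^{-1}$.

\begin{thm}\label{green}
Under the assumptions of Theorem \ref{alloy} or Theorem \ref{onsite} there are $\delta,\gamma,c>0$ such that, for all large $R$ and all $E\in[E^*-\delta,E^*]$,
\[
\P\Big(|G_R(x,y)|\le2e^{\sqrt R-\gamma\dist(x,y)}\ \text{ for all }x,y\in\cT_R\Big)\ge1-e^{-c\cL(R)} .
\]
\end{thm}

\subsection{New ingredients of the proof}
As in \cite{Bou04}, we obtain the Wegner estimate by multiplying gains from a geometric sequence of annuli around the resonant region. The differences are as follows.
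\begin{itemize}
\item If an eigenfunction is not too small at $N$ sites out of $N'$, the generalized Sperner theorem of \cite{DS20} gives a probability bound of order $\sqrt{N'}/N$. This is the origin of the threshold $R^{d/2}$. Lemma \ref{dist} gives a bound of order $N^{-1/2}$, whatever $N'$ is. We locate the influential sites by reading the variables adaptively, and then use the argument by which O'Donnell and Servedio \cite{OS07} bound the influence of a monotone decision tree. A logarithmic determinant handles multiple eigenvalues. As a result, $R$ sites in an annulus of radius about $R$ are enough in every dimension. Adaptive revealing is also used in \cite{LLZ26}, for the different purpose of proving unique continuation.
\item The on-site case needs no free sites. A change at one site moves an effective Hamiltonian by a matrix of rank one. The sign of this matrix may be the wrong one, but it is determined locally, so monotonicity is restored by relabeling the two values.
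\item At the initial scales, a matrix concentration inequality replaces the uncertainty principle of Klopp \cite{Klo02} used in \cite{LSZ25}. It sees only the measure of the set where $\widehat T$ is nearly maximal. Such inequalities are a familiar tool in the sampling of band-limited functions \cite{BG12}.
\item Unique continuation for typical $T$ comes from a lower bound for the Mahler measure of a sparse polynomial. In the other direction, Theorem \ref{counter} comes from a dense set of hoppings with finitely supported eigenfunctions near the edge.
\end{itemize}

\subsection{Structure of the paper and the notation}
Sections \ref{s:init} and \ref{s:large} prove Theorem \ref{green}, and Section \ref{s:energy} deduces localization. In the on-site case these sections assume a property (UC), which is verified in Section \ref{s:uc}. Section \ref{s:counter} proves Theorem \ref{counter}. Two quoted inequalities are stated in Appendix \ref{s:app}.
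\begin{itemize}
\item The constants $C,c>0$ depend only on $d,T,u,\mu$, and ``large'' means large in terms of these data. Energies lie in $[E^*-1,E^*]$ and decay rates $\gamma$ lie in $(0,c_0/2]$.
\item $\|\cdot\|$ is the $\ell^2$ norm or the operator norm, and $vv^*$ is the operator $\langle v,\cdot\rangle v$.
\item We write $H_D=T_D+\sum_{m\in\cT_D}\omega_mu_m$, where $u_m$ is multiplication by the periodization of $u(\cdot-m)$. Both $|T_D(x,m)|$ and $u_m(x)$ are at most $Ce^{-c_0\dist(x,m)}$.
\item By (H2) we can fix $\kappa>0$ such that $\P(|\omega_0-y|\ge\kappa)\ge\kappa$ for all $y\in\R$.
\end{itemize}

\section{Green's function estimates at the initial scales}\label{s:init}

\subsection{Regular and free sites}
We run the induction on approximate columns of the Green's function, so that boundary conditions play no role. Put $\|g\|_{x,\gamma}=\sum_ye^{\gamma|y-x|}|g(y)|$.

\begin{defn}
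Fix $E$ and $\omega\in[\omega_-,\omega_+]^{\Z^d}$. A site $x$ is \emph{$(L,\gamma)$-regular} if there is $g$ supported in $\Lambda_L(x)$ such that
\[
\|g\|_{x,\gamma}\le e^L,\qquad\|(H(\omega')-E)g-\delta_x\|_{x,\gamma}\le\tfrac12
\]
for every $\omega'\in[\omega_-,\omega_+]^{\Z^d}$ that agrees with $\omega$ on $\Lambda_L(x)$. A site $m$ is \emph{$(L,\gamma)$-free} if all sites of $\Lambda_L(m)$ are $(L,\gamma)$-regular, whatever value in $[\omega_-,\omega_+]$ is given to $\omega_m$.
\end{defn}

Both conditions are closed in $\omega$. Regularity of $x$ depends only on the variables in $\Lambda_L(x)$, and it persists when $L$ increases or $\gamma$ decreases. Freeness of $m$ depends only on the variables in $\Lambda_{2L}(m)\setminus\{m\}$. Let $p(L,\gamma)$ be the probability that $0$ is not regular, and $q(L,\gamma)$ the probability that $0$ is not free. Free sites are used only in the alloy case.

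\begin{lem}\label{unfold}
Suppose that $|G_D(y,0)|\le Be^{-\gamma|y|}$ for all $y\in\Lambda_D$. Let $g=\one_{\Lambda_{D/2}}G_D(\cdot,0)$, viewed as a function on $\Z^d$. If $\omega'=\omega$ on $\Lambda_D$, then
\begin{equation}\label{resid}
\big|\big((H(\omega')-E)g-\delta_0\big)(y)\big|\le CBe^{-\gamma\max(|y|,D/2)},\qquad y\in\Z^d .
\end{equation}
If moreover $D$ is large, $D^{-1/2}\le\theta<\gamma$ and $B\le e^{\theta D/8}$, then $0$ is $(D,\gamma-\theta)$-regular.
\end{lem}

\begin{proof}
For $|y|>D/2$ the left side of \eqref{resid} is $|Tg(y)|$. This is at most $CBe^{-\gamma|y|}$ because $\gamma\le c_0/2$. Let $|y|\le D/2$, and let $\tilde g$ be the periodic extension of $G_D(\cdot,0)$. Then $((H(\omega^D)-E)\tilde g)(y)=\delta_0(y)$, so the left side equals
\[
\big|(V_{\omega'}-V_{\omega^D})(y)\,g(y)-T(\tilde g-g)(y)\big| .
\]
The first term is at most $CBe^{-c_0D/4}$, and so is the contribution to the second term of the sites outside $\Lambda_D$. On $\Lambda_D$ we have $|\tilde g-g|\le Be^{-\gamma D/2}$. This proves \eqref{resid}.

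By \eqref{resid}, the $\|\cdot\|_{0,\gamma-\theta}$ norm of the error is at most $CB\theta^{-d}e^{-\theta D/4}\le\frac12$. Also $\|g\|_{0,\gamma-\theta}\le B(D+1)^d\le e^D$.
\end{proof}

\subsection{A Lifshitz tail estimate}

\begin{lem}\label{lif}
There is an integer $\beta\ge1$ such that, with $\delta(D)=(\log D)^{-\beta}$, the following holds for large $D$ and any $m\in\cT_D$. With probability at least $1-e^{-(\log D)^2}$ we have $H_D\le E^*-2\delta(D)$, whatever value in $[\omega_-,\omega_+]$ is given to $\omega_m$.
\end{lem}

\begin{proof}
Write $\delta=\delta(D)$. Let $P$ be the spectral projection of $M-T_D$ on $[0,\sqrt\delta]$. All diagonal entries of $P$ are equal to the proportion $\vartheta$ of frequencies $\theta\in(2D+1)^{-1}\Z^d/\Z^d$ with $M-\widehat T(\theta)\le\sqrt\delta$. The function $M-\widehat T$ is real analytic and not identically zero, so it satisfies the \L ojasiewicz bound $\operatorname{mes}\{M-\widehat T\le s\}\le Cs^c$. It is also Lipschitz, and $1/D=o(\sqrt\delta)$. Hence, for a suitable $\beta$,
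\[
\vartheta\le\operatorname{mes}\{M-\widehat T\le2\sqrt\delta\}\le C(\log D)^{-3}.
\]

Let $z_x$ be the indicator of $\omega_x\le\omega_+-\kappa$. Its mean $\bar z$ is at least $\kappa$. The matrices $X_x=(\bar z-z_x)P\delta_x\delta_x^*P$ are independent and centered. They satisfy $X_x^2\le\vartheta P\delta_x\delta_x^*P$, and these upper bounds add up to $\vartheta P$. By Theorem \ref{tropp}, we have $\sum_xX_x\le\kappa/2$ outside an event of probability $(2D+1)^de^{-\kappa^2/(32\vartheta)}\le e^{-(\log D)^2}$. In that case the projection $Z=\sum_{x\ne m}z_x\delta_x\delta_x^*$ satisfies
\begin{equation}\label{sampling}
PZP\ge(\kappa/2-\vartheta)P\ge\tfrac{\kappa}{4}P .
\end{equation}
For every value of $\omega_m$ we have $E^*-H_D\ge(M-T_D)+\kappa u(0)Z$. Suppose a unit vector $\psi$ satisfies $\langle\psi,(E^*-H_D)\psi\rangle<2\delta$. Then $\|(1-P)\psi\|^2\le2\sqrt\delta$ and $\|Z\psi\|^2\le C\delta$. Thus $\|P\psi\|=1-o(1)$ and $\|ZP\psi\|=o(1)$, which contradicts \eqref{sampling}.
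\end{proof}

\begin{prop}\label{init}
Let $L_0$ be large, $\delta=\delta(L_0)$ and $\gamma_0=\delta^2$. For every $E\in[E^*-\delta,E^*]$,
\[
p(L_0,\gamma_0)\le q(L_0,\gamma_0)\le(2L_0+1)^de^{-(\log L_0)^2}.
\]
\end{prop}

\begin{proof}
Let $D=L_0$ and suppose that $H_D\le E^*-2\delta$, so that $\|G_D\|\le1/\delta$. With $\phi(y)=2\gamma_0\dist(y,0)$, Schur's test gives $\|e^\phi H_De^{-\phi}-H_D\|\le C\gamma_0\le\delta/2$. Hence $|G_D(y,0)|\le2\delta^{-1}e^{-2\gamma_0|y|}$. By Lemma \ref{unfold}, the site $0$ is $(L_0,\gamma_0)$-regular. Now apply this argument and Lemma \ref{lif} to the torus centered at each $x\in\Lambda_{L_0}$, with $m=0$.
\end{proof}

\section{Green's function estimates at the large scales}\label{s:large}

In the on-site case we assume that a solution cannot live on a cube of radius $r$ together with $r$ further sites. To state this precisely, let $a\ge1$ be an integer and put $h(r)=(\log r)^a$. Let $\cU_r$ be the set of functions $\psi$ on $\Z^d$ such that
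\begin{itemize}
\item $\|\psi\|_\infty=1$, and $|\psi(x)|\le e^{-|x|/h(r)}$ for $|x|>r$;
\item $\supp\psi\subset\Lambda_r\cup F$ for some $F\subset\Lambda_{r^2}$ with $\#F\le r$.
\end{itemize}

\medskip\noindent\textbf{(UC)} \emph{There is $\delta_*>0$ such that, for every $a$ and all sufficiently large integers $r$,}
\[
\|(H(\omega)-E)\psi\|_\infty\ge e^{-h(r)^2r}
\]
\emph{whenever $\psi\in\cU_r$, $\omega\in(\supp\mu)^{\Z^d}$ and $E^*-\delta_*\le E\le E^*-1/h(r)$.}
\medskip

In the alloy case we put $\delta_*=1$. In this section $E\in[E^*-\delta_*,E^*]$ is fixed, and
\[
a=2\beta+1,\qquad\alpha=16d+2,\qquad K=4\alpha^2,\qquad\eta=\frac1{3K}.
\]
The words regular and free refer to a pair $(\ell,\gamma)$, where $\ell$ is a large integer and $\gamma\ge\frac12(\log\ell)^{-2\beta}$. On $\cT_D$ they refer to the configuration $\omega^D$. We write $A=H_D-E$.

\subsection{A coupling lemma}

\begin{lem}\label{couple}
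Let $D\ge\ell$ and $\cC\subset\cT_D$, and suppose that all sites outside $\cC$ are regular. If $0\le\tau\le2$ and $f=(A+\tau\one_\cC)\psi$, then
\begin{equation}\label{key}
|\psi(x)|\le2e^\ell\max_ye^{-\gamma\dist(x,y)}|f(y)|+6e^{\ell-\gamma\dist(x,\cC)}\|\one_\cC\psi\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
The norm $\|X\|_\gamma=\max_x\sum_ye^{\gamma\dist(x,y)}|X(x,y)|$ is submultiplicative. For $x\notin\cC$, let $g_x$ be the periodization of the function given by regularity. Let $\Gamma_0$ be the matrix whose row $x$ is $\overline{g_x}$ for $x\notin\cC$ and zero for $x\in\cC$. Since $A$ is self-adjoint,
\[
\Gamma_0A=1-\one_\cC+X,\qquad\|\Gamma_0\|_\gamma\le e^\ell,\qquad\|X\|_\gamma\le\tfrac12 .
\]
Put $\Pi=(1+X)^{-1}$ and $\Gamma=\Pi\Gamma_0$. Then $\|\Pi\|_\gamma\le2$, $\|\Gamma\|_\gamma\le2e^\ell$ and $1=\Gamma A+\Pi\one_\cC$. Therefore $\psi=\Gamma f+(\Pi-\tau\Gamma)\one_\cC\psi$, which gives \eqref{key}.
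\end{proof}

\subsection{An adaptive distributional inequality}
Let $\ell\le D\le\ell^\alpha$. Then $\#\cT_D$ is at most a fixed power of $\ell$, and $\zeta=e^{-\gamma\ell^2/4}$ is smaller than $e^{-C\ell}$ for any fixed $C$.

Fix a non-empty set $\cC\subset\cT_D$ and put $n=\#\cC$. Fix a set $F\subset\cT_D$ whose points are at distance at least $\ell^2$ from each other and from $\cC$. Fix $\omega$ outside $F$. For each $m\in F$, fix two values in $[\omega_-,\omega_+]$ that differ by at least $\kappa$. Each choice $\eps\in\{0,1\}^F$ of these values gives a matrix $A_\eps$.

In the on-site case we call these $2^{\#F}$ configurations \emph{admissible}. In the alloy case we call admissible all configurations with values in $[\omega_-,\omega_+]$ on $F$. We say that these data are \emph{safe} if all sites outside $\cC$ are regular for every admissible configuration.

\begin{lem}\label{dist}
Assume that the data are safe. Let $t\ge\ell^2$ and let $N\ge1$ be an integer. In the alloy case assume that $\#F=N$. Let $\cA$ be the set of $\eps$ for which there is $\psi$ with
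\[
\|\psi\|_\infty\le1,\qquad\|A_\eps\psi\|\le e^{-8t},\qquad\#\{m\in F:\langle\psi,u_m\psi\rangle\ge e^{-2t}\}\ge N .
\]
Then, for uniformly distributed $\eps$, we have $\P(\cA)\le32n^2/\sqrt N$.
\end{lem}

\begin{proof}
We may assume that $N\ge n$.

\smallskip\noindent\emph{Step 1: an effective Hamiltonian on $\cC$.}
We first find $\tau\in[1,2]$ such that
\begin{equation}\label{Gbound}
G:=(A+\tau\one_\cC)^{-1}\ \text{ satisfies }\ \|G\|\le e^{8\ell}\ \text{ for every admissible configuration.}
\end{equation}
Fix one admissible matrix $A_0$. By \eqref{key}, $\|\psi\|\le e^{2\ell}(\|f\|+\|\one_\cC\psi\|)$. So a unit eigenvector of $A_0+\tau\one_\cC$ whose eigenvalue lies in $[-e^{-5\ell},e^{-5\ell}]$ has $\|\one_\cC\psi\|^2\ge e^{-4\ell}/4$. The analytic eigenvalue branches are non-decreasing in $\tau$, with derivative $\|\one_\cC\psi\|^2$. Hence each branch lies in that interval for a set of $\tau\in[1,2]$ of measure at most $8e^{-\ell}$. As $8e^{-\ell}\#\cT_D<1$, there is $\tau$ with $\|(A_0+\tau\one_\cC)^{-1}\|\le e^{5\ell}$.

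Let $A$ be another admissible matrix and $f=(A+\tau\one_\cC)\psi$. The potential $A-A_0$ is bounded, and it is at most $Ce^{-c_0\ell^2/4}$ within distance $\ell^2/2$ of $\cC$. At the other sites we estimate $\psi$ by \eqref{key}. This gives $\|(A-A_0)\psi\|\le e^{2\ell}\|f\|+\zeta\|\psi\|$. Therefore $\|\psi\|\le e^{5\ell}(\|f\|+e^{2\ell}\|f\|+\zeta\|\psi\|)$, and \eqref{Gbound} follows. Applying \eqref{key} to the columns of $G$, we also get
\begin{equation}\label{offdiag}
|G(m,m')|\le\zeta\qquad\text{for distinct }m,m'\in F .
\end{equation}

Define on $\ell^2(\cC)$ the self-adjoint matrix
\[
S_\eps=\tau^{-1}-\one_\cC G_\eps\one_\cC,\qquad\|S_\eps\|\le e^{9\ell}.
\]
Let $\eps\in\cA$, let $\psi$ be as in the definition of $\cA$, and put $v=\one_\cC\psi$. Then $\psi=G_\eps A_\eps\psi+\tau G_\eps v$, and so $\tau S_\eps v=\one_\cC G_\eps A_\eps\psi$. With $s=e^{-7t}$ we obtain
\begin{equation}\label{vprop}
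\|v\|^2\le n,\qquad\|S_\eps v\|\le s,\qquad\|u_m^{1/2}G_\eps v\|\ge\tfrac13e^{-t}\ \text{ for at least $N$ sites }m\in F .
\end{equation}

\smallskip\noindent\emph{Step 2: monotonicity.}
For a function of $\eps$, let $\nabla_m$ denote its value at $\eps_m=1$ minus its value at $\eps_m=0$. We claim that the two values at each site can be labeled so that
\begin{equation}\label{mono}
\nabla_mS\ge e^{-18\ell}\,\one_\cC G_\eps u_mG_\eps\one_\cC\ge0\qquad\text{for all $\eps$ and $m$.}
\end{equation}

In the alloy case, give the label $1$ to the larger value. Let $G^\theta$ be the matrix $G$ obtained from $\eps$ by setting $\omega_m=\theta$. The derivative of $S$ in $\theta$ is $\one_\cC G^\theta u_mG^\theta\one_\cC$. The identity $G_\eps=G^\theta+(\theta-\omega_m(\eps))G_\eps u_mG^\theta$ shows that $\|u_m^{1/2}G_\eps v\|\le Ce^{8\ell}\|u_m^{1/2}G^\theta v\|$ for all $v$. Integration over an interval of length at least $\kappa$ gives \eqref{mono}.

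In the on-site case, let $\eps'$ be $\eps$ with the bit $m$ flipped, and let $J$ be the resulting change of $\omega_m$. The resolvent identity gives
\[
S_{\eps'}-S_\eps=k\,y_m(\eps)y_m(\eps)^*,\qquad y_m(\eps)=\one_\cC G_\eps\delta_m,\qquad k=\frac{J}{1+JG_\eps(m,m)}=J\big(1-JG_{\eps'}(m,m)\big).
\]
By \eqref{Gbound}, the real number $k$ satisfies $e^{-9\ell}\le|k|\le e^{9\ell}$. By \eqref{offdiag}, changing any of the other bits changes $1/k=1/J+G_\eps(m,m)$ by at most $C\zeta^2\#F$. So the sign of $k$ depends only on $\eps_m$. The reverse flip has coefficient $-J(1+JG_\eps(m,m))$, which has the opposite sign. We label the two values so that $k>0$ when $\eps_m=0$. Then $\nabla_mS=|k|\,y_m(\eps)y_m(\eps)^*$ for either value of $\eps_m$, and \eqref{mono} follows.

\smallskip\noindent\emph{Step 3: finding the influential sites.}
We describe a procedure which reads at most $N$ bits. Each bit is selected using only the bits read before it. The set $\cR=\cR(\eps)$ of sites read will satisfy
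\begin{equation}\label{found}
\#\{m\in\cR:\|u_m^{1/2}G_\eps v\|\ge e^{-2t}\}\ge\lfloor N/n\rfloor\qquad\text{for $\eps\in\cA$ and $v$ as in \eqref{vprop}.}
\end{equation}
In the alloy case take $\cR=F$.

In the on-site case there are $\lfloor N/n\rfloor$ rounds. At the start of a round, let $U$ be the set of unread sites. Let $\eps^\circ$ agree with $\eps$ outside $U$ and vanish on $U$. Among the vectors $y_m(\eps^\circ)$, $m\in U$, select a basis of their span with maximal volume, breaking ties by a fixed rule. Read the corresponding bits, of which there are at most $n$. By Cramer's rule, each $y_m(\eps^\circ)$ with $m\in U$ is a combination of the selected vectors with coefficients of modulus at most one.

Let $\eps\in\cA$. Put $Y_m=(G_\eps v)(m)$ and $Y_m^\circ=(G_{\eps^\circ}v)(m)=\langle y_m(\eps^\circ),v\rangle$. Let $Y_*$ and $Y_*^\circ$ be the maxima of their moduli over $U$. The potential $A_\eps-A_{\eps^\circ}$ is supported in $U$. So the resolvent identity, \eqref{Gbound} and \eqref{offdiag} give, for $m\in U$,
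\begin{equation}\label{compare}
|Y_m|\le e^{9\ell}|Y_m^\circ|+C\zeta\,\#F\,Y_*^\circ,\qquad|Y_m^\circ|\le e^{9\ell}|Y_m|+C\zeta\,\#F\,Y_* .
\end{equation}
In particular $e^{-10\ell}Y_*\le Y_*^\circ\le e^{10\ell}Y_*$. Fewer than $N$ sites have been read before this round, so $Y_*\ge\frac13e^{-t}$ by \eqref{vprop}. One of the selected sites has $|Y_m^\circ|\ge Y_*^\circ/n$. For this site the second inequality in \eqref{compare} gives
\[
|Y_m|\ge e^{-9\ell}\,Y_*^\circ/(2n)\ge e^{-19\ell-t}/(6n)\ge e^{-2t}.
\]
Thus every round contributes a site to \eqref{found}.

\smallskip\noindent\emph{Step 4: a monotone function with large increments.}
Put
\[
\varphi(\lambda)=\operatorname{sign}(\lambda)\log\frac{|\lambda-is|}{s},\qquad\Theta(S)=\operatorname{Tr}\varphi(S).
\]
The function $\varphi$ is increasing, so $\Theta$ is monotone by the min-max principle. Also $|\Theta(S_\eps)|\le8nt$. We claim that
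\begin{equation}\label{jump}
\|v\|^2\le n,\quad\|Sv\|\le s,\quad P\ge0,\quad\langle v,Pv\rangle\ge e^{-5t}\quad\Longrightarrow\quad|\Theta(S\pm P)-\Theta(S)|\ge t .
\end{equation}
The vector $y=\langle v,Pv\rangle^{-1/2}Pv$ satisfies $yy^*\le P$ and $|\langle v,y\rangle|^2\ge e^{-5t}$. By monotonicity we may replace $P$ by $yy^*$. All ordered eigenvalues move in the same direction, and $\big||\varphi(\lambda')|-|\varphi(\lambda)|\big|\le|\varphi(\lambda')-\varphi(\lambda)|$. Hence
\[
|\Theta(S\pm yy^*)-\Theta(S)|\ge\log\left|\frac{\det(S\pm yy^*-is)}{\det(S-is)}\right|=\log\big|1\pm\langle y,(S-is)^{-1}y\rangle\big| .
\]
Since $\langle v,y\rangle=\langle(S+is)v,(S-is)^{-1}y\rangle$, we have
\[
\operatorname{Im}\langle y,(S-is)^{-1}y\rangle=s\|(S-is)^{-1}y\|^2\ge\frac{s|\langle v,y\rangle|^2}{\|(S+is)v\|^2}\ge\frac{e^{-5t}}{2ns}\ge e^t .
\]
This proves \eqref{jump}.

\smallskip\noindent\emph{Step 5: conclusion.}
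Regard $\Theta=\Theta(S_\eps)$ as a function of $\eps$. By \eqref{mono}, $\nabla_m\Theta\ge0$ everywhere. By \eqref{mono}, \eqref{found} and \eqref{jump} with $P=\nabla_mS$, for $\eps\in\cA$ we have $\nabla_m\Theta\ge t$ at $\lfloor N/n\rfloor$ or more sites of $\cR$.

Let $\sigma_m=2\eps_m-1$. The event $\{m\in\cR\}$ does not depend on $\eps_m$, so $\E[\one_{m\in\cR}\nabla_m\Theta]=2\E[\one_{m\in\cR}\Theta\sigma_m]$. Taken in the order of reading, $\sum_{m\in\cR}\sigma_m$ is a martingale with at most $N$ steps of size one. Therefore
\[
t\lfloor N/n\rfloor\,\P(\cA)\le\E\sum_{m\in\cR}\nabla_m\Theta=2\,\E\Big[\Theta\sum_{m\in\cR}\sigma_m\Big]\le16nt\sqrt N .
\]
Since $\lfloor N/n\rfloor\ge N/(2n)$, the lemma follows.
\end{proof}

\subsection{The Wegner estimate}
Let $\tilde\omega$ be an independent copy of $\omega$. Exchanging $\omega_m$ and $\tilde\omega_m$ will supply the fair bits; this is a simple form of the Bernoulli decomposition of \cite{AGKW09}. Call a site of $\cT_D$ \emph{stable} if it is regular and stays regular when any one variable $\omega_m$, $m\in\cT_D$, is replaced by $\tilde\omega_m$. Then
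\begin{equation}\label{unstable}
\P(x\text{ is unstable})\le\big(1+(2\ell+1)^d\big)\,p(\ell,\gamma),
\end{equation}
and these events are independent for sites at mutual distance greater than $2\ell$.

For $\ell^{16d}\le\rho\le\ell^{16d+1}$ put $D=\lfloor\rho\ell^{2\eta}\rfloor$. Let $\cE(\rho)$ be the event that the unstable sites of $\cT_D$ lie in $\Lambda_\rho$ and can be covered by $K$ cubes of radius $2\ell$.

\begin{prop}\label{wegner}
Assume \textup{(UC)} in the on-site case and $q(\ell,\gamma)\le\frac12$ in the alloy case. There is a constant $c_1>0$ such that, for large $\ell$,
\[
\P\Big(\cE(\rho)\ \text{ and }\ \dist(E,\sigma(H_D))\le e^{-\rho\ell^\eta}\Big)\le e^{-c_1\cL(\ell)} .
\]
\end{prop}

\begin{proof}
If $E\ge E^*-\delta(D)$, this follows from Lemma \ref{lif}. We may therefore assume that $E\le E^*-1/h(r)$ for all $r\ge\ell$. Put $b=\lceil h(D)\rceil$ and $N=\ell^{12d}$. For $1\le k\le k_*=\lfloor\eta\log\ell/(10\log b)\rfloor$ define
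\[
r_k=b^{5k}\lceil\rho\rceil,\qquad t_k=2b^2r_k,\qquad W_k=\{x:r_k<|x|\le b^4r_k\}.
\]
Then $k_*\ge c\log\ell/\log\log\ell$ and $10t_k\le b^4r_k\le\rho\ell^\eta\le D/2$.

\smallskip\noindent\emph{Step 1: decay of the resonant eigenvector.}
Let $\psi$ be an eigenvector of $H_D$ for an eigenvalue nearest to $E$, with $\|\psi\|_\infty=1$. We choose it as a measurable function of $\omega$ alone. Suppose that the event in the proposition occurs. Let $\cC$ be the part of $\Lambda_\rho$ covered by the $K$ cubes. It is one of at most $(\#\cT_D)^K$ sets, and $n=\#\cC\le C\ell^d$.

Apply \eqref{key} with $\tau=0$. It shows that $\cC\ne\emptyset$. Since $\gamma\ge8/h(\ell)$, it also gives
\begin{equation}\label{decay}
|\psi(x)|\le\exp\big(-\min(|x|,\rho\ell^\eta)/h(\ell)\big)\qquad\text{for }|x|\ge2\rho .
\end{equation}
So $|\psi|$ attains its maximum in $\Lambda_{2\rho}$, and
\begin{equation}\label{tail}
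\|A\psi\|_\infty\le e^{-10t_k},\qquad|\psi(x)|\le e^{-10t_k}\quad\text{for }|x|>b^4r_k .
\end{equation}

\smallskip\noindent\emph{Step 2: many influential sites in each annulus.}
Call $m\in W_k$ \emph{visible} if $\langle\psi,u_m\psi\rangle\ge e^{-2t_k}$, and \emph{active} if $|\omega_m-\tilde\omega_m|\ge\kappa$. Given $\omega$, the sites are active independently, each with probability at least $\kappa$.

Consider first the on-site case. We claim that $W_k$ contains at least $r_k$ visible sites. If not, let $\psi'$ be the restriction of $\psi$ to the union of $\Lambda_{r_k}$ and the visible sites of $W_k$. By \eqref{decay}, $\psi'\in\cU_{r_k}$. By \eqref{tail}, $\|\psi-\psi'\|_\infty\le e^{-t_k}$ on the torus, and so $\|A\psi'\|_\infty\le Ce^{-t_k}$. As $\psi'$ is supported in $\Lambda_{D/2}$, passing from $\cT_D$ to $\Z^d$ produces an error of at most $Ce^{-c_0D/4}$. Hence
\[
\|(H(\omega^D)-E)\psi'\|_\infty\le Ce^{-t_k}<e^{-h(r_k)^2r_k},
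\]
which contradicts (UC).

The visible sites depend only on $\omega$. By Hoeffding's inequality, after discarding an event of probability at most $e^{-\ell}$, each $W_k$ contains at least $\kappa r_k/2$ sites that are visible and active. At least $N$ of them lie in a single coset of $\ell^2\Z^d$. There are at most $\ell^{2dk_*}$ ways to choose one coset for each $k$. Given such a choice, call the points of $W_k$ in the chosen coset \emph{candidates}, and let $F_k$ be the set of active candidates in $W_k$.

In the alloy case, the candidates in $W_k$ are the points $m\in\ell^2\Z^d$ with $r_k<|m|\le2r_k$. There are at least $\ell^{14d}$ of them. They are all visible, because $\langle\psi,u_m\psi\rangle\ge C_1^{-1}e^{-3C_1r_k}$. The events that a candidate is both active and free are independent, and each has probability at least $\kappa/2$. After discarding an event of probability at most $e^{-\ell}$, we can let $F_k$ consist of the first $N$ active free candidates of $W_k$ in lexicographic order.

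\smallskip\noindent\emph{Step 3: multiplying the gains.}
Fix the set $\cC$ and the cosets. Condition on $\omega_m,\tilde\omega_m$ for all $m$ that are not candidates, and on the unordered pairs $\{\omega_m,\tilde\omega_m\}$ for the candidates. This determines $F=\bigcup_kF_k$. Indeed, being active is symmetric in the pair, and the freeness of a candidate does not involve the variable at any candidate. Condition also on $\omega_m$ for the candidates outside $F$. What remains is a uniformly distributed $\eps=(\eps^{(1)},\dots,\eps^{(k_*)})$, where $\eps^{(k)}\in\{0,1\}^{F_k}$ records which element of each pair is $\omega_m$.

A cube of radius $\ell$ contains at most one point of $F$. So if all sites outside $\cC$ are stable for some $\eps$, then the data are safe; in the alloy case we use here that the points of $F$ are free. Safety does not depend on $\eps$. We may therefore assume it, since otherwise the event under study has conditional probability zero.

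Let $\cA_k$ be the set of $\eps$ such that the configuration $(\eps^{(1)},\dots,\eps^{(k)},0,\dots,0)$ has the property defining $\cA$ in Lemma \ref{dist}, with $F_k$ and $t_k$ in place of $F$ and $t$. The set $\cA_k$ depends only on $\eps^{(1)},\dots,\eps^{(k)}$, and Lemma \ref{dist} gives
\[
\P\big(\cA_k\mid\eps^{(1)},\dots,\eps^{(k-1)}\big)\le32n^2/\sqrt N\le C\ell^{-4d}.
\]
The sites of $F_j$ with $j>k$ lie outside $\Lambda_{b^5r_k}$. By \eqref{tail} and the decay of $u$, changing the variables there changes $A\psi$ by at most $e^{-9t_k}$ in norm. So the eigenvector $\psi$ shows that $\eps\in\cA_k$ for every $k$. Summing over $\cC$ and the cosets, we bound the probability in the proposition by
\[
e^{-\ell}+(\#\cT_D)^K\big(C\ell^{2d}\ell^{-4d}\big)^{k_*}\le e^{-\ell}+\ell^{\,C-k_*}\le e^{-c_1\cL(\ell)} .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{green}}\label{ss:ind}
In the on-site case we assume (UC). Let $c_2=c_1/(2\alpha^2)$. Take $L_0$ large, so that in particular $\delta=\delta(L_0)\le\delta_*$, and let $E\in[E^*-\delta,E^*]$. Define
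\[
L_{i+1}=L_i^\alpha,\qquad\gamma_0=\delta^2,\qquad\gamma_{i+1}=\gamma_i-L_i^{-\eta/2}.
\]
Then $\gamma_i\ge\gamma_0/2\ge\frac12(\log L_i)^{-2\beta}$ for all $i$. Write $p_i=p(L_i,\gamma_i)$ and $q_i=q(L_i,\gamma_i)$. We prove by induction that
\begin{equation}\label{induction}
p_i\le e^{-c_2\cL(L_i)},\qquad q_i\le\tfrac14+\sum_{j<i}L_j^{-1}\le\tfrac12 .
\end{equation}
The case $i=0$ is Proposition \ref{init}. Assume \eqref{induction} for some $i$, and put $\ell=L_i$ and $L=L_{i+1}$.

Suppose that $0$ is $(\ell,\gamma_i)$-free and that all sites of $\Lambda_L$ are $(\ell,\gamma_i)$-regular. Then $0$ is $(L,\gamma_{i+1})$-free, because the $(\ell,\gamma_i)$-regularity of a site outside $\Lambda_\ell$ does not involve $\omega_0$. Hence $q_{i+1}\le q_i+(2L+1)^dp_i\le q_i+1/\ell$.

For $0\le j<K$ put $\rho_j=\ell^{16d+3\eta j}$ and $D_j=\lfloor\rho_j\ell^{2\eta}\rfloor\le L$. By \eqref{unstable}, the expected number of unstable sites in $\cT_{D_j}$ is at most $p'=e^{-c_2\cL(\ell)/2}$. We discard two kinds of events.
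\begin{itemize}
\item The event that $\cT_{D_j}$ has an unstable site outside $\Lambda_{\rho_j}$ depends only on the variables with $\rho_j-\ell<|m|\le D_j$. These $K$ annuli are disjoint. So the probability that this happens for every $j$ is at most $(p')^K$.
\item For each $j$, the probability that $\cT_{D_j}$ has $K$ unstable sites at mutual distance greater than $2\ell$ is at most $(p')^K$. Otherwise its unstable sites can be covered by $K$ cubes of radius $2\ell$.
\end{itemize}
Now apply Proposition \ref{wegner} for each $j$. Outside an event of probability at most
\[
(K+1)(p')^K+Ke^{-c_1\cL(\ell)}=(2K+1)e^{-2\alpha^2c_2\cL(\ell)}\le e^{-c_2\cL(L)},
\]
there is a $j$ such that $\cE(\rho_j)$ holds and $\|G_{D_j}\|\le e^{\rho_j\ell^\eta}$. For this $j$, Lemma \ref{couple} with $\cC=\Lambda_{\rho_j}$ and $\tau=0$ gives
\[
|G_{D_j}(y,0)|\le e^{2\rho_j\ell^\eta}e^{-\gamma_i|y|}.
\]
By Lemma \ref{unfold} with $\theta=\ell^{-\eta/2}$, the site $0$ is $(D_j,\gamma_{i+1})$-regular, and hence $(L,\gamma_{i+1})$-regular. This proves \eqref{induction}.

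Given a large $R$, choose $i$ with $L_i\le\sqrt R<L_{i+1}$. With probability at least $1-(2R+1)^dp_i\ge1-e^{-c\cL(R)}$, all sites of $\cT_R$ are $(L_i,\gamma_i)$-regular. Lemma \ref{couple} with $\cC=\emptyset$ then shows that $H_R-E$ is invertible, and it gives the bound of Theorem \ref{green} with $\gamma=\gamma_0/2$. \qed

\section{Elimination of the energy}\label{s:energy}

Let $\delta$ and $\gamma$ be as in Theorem \ref{green}, and put $I=[E^*-\delta,E^*]$. Let $H_{R,x}$ be the periodic operator built on $\Lambda_R(x)$. Define $\Sigma_R(x)$ as the set of $E\in I$ such that either $E\in\sigma(H_{R,x})$ or
\[
|(H_{R,x}-E)^{-1}(y,x)|\ge3e^{\sqrt R-\gamma|y-x|}\quad\text{for some }y\in\Lambda_R(x).
\]
See \cite{Chu14} for a related passage from fixed to variable energy.

\begin{lem}\label{two}
If $R$ is large and $|x-x'|>2R$, then $\P(\Sigma_R(x)\cap\Sigma_R(x')\ne\emptyset)\le e^{-c\cL(R)}$.
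\end{lem}

\begin{proof}
By Cramer's rule, $\Sigma_R(x)$ is a union of $\#\Lambda_R$ sets of the form $\{E\in I:P(E)\ge0\}$, where $P$ is a real polynomial of degree at most $2\#\Lambda_R$. So it consists of at most $R^C$ closed intervals, some of which may be points. If two closed intervals meet, then the left end point of one lies in the other. The sets $\Sigma_R(x)$ and $\Sigma_R(x')$ are independent. Condition on either of them, and apply Theorem \ref{green} to the other at each left end point. This gives the bound $2R^Ce^{-c\cL(R)}$, and it remains to decrease $c$.
\end{proof}

\begin{proof}[Proof of \textup{(AL)} and \textup{(DL)} from Theorem \ref{green}]
Suppose that $(H-E)\psi=0$ and $|\psi(y)|\le B(1+|y|)^d$. If $E\in I\setminus\Sigma_R(x)$, pair this equation with the function $g$ of Lemma \ref{unfold}, centered at $x$. By \eqref{resid}, if $R$ is large and $|x|\le4R$, then
\begin{equation}\label{small}
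|\psi(x)|\le Ce^{\sqrt R}\sum_ye^{-\gamma\max(|y-x|,R/2)}|\psi(y)|\le Be^{-\gamma R/3}.
\end{equation}

We use the standard eigenfunction expansion (cf.\ \cite{Kir08}). Let $\nu_{xy}=\langle\delta_x,\one_{(\cdot)}(H)\delta_y\rangle$, and put
\[
\nu=\sum_x(1+|x|)^{-2d}\nu_{xx},\qquad\varrho_E(x,y)=\frac{d\nu_{xy}}{d\nu}(E).
\]
The total mass of $\nu$ is a finite constant. For $\nu$-almost every $E$, the matrix $\varrho_E$ is positive semidefinite and $\sum_x(1+|x|)^{-2d}\varrho_E(x,x)=1$. So $|\varrho_E(x,y)|\le(1+|x|)^d(1+|y|)^d$. Moreover $\sum_zH(x,z)\nu_{zy}(dE)=E\,\nu_{xy}(dE)$, and hence the columns of $\varrho_E$ solve $(H-E)\psi=0$.

Let $R=\lfloor|x|/3\rfloor$, and suppose that $\Sigma_R(0)$ and $\Sigma_R(x)$ are disjoint. For $\nu$-almost every $E\in I$, we can apply \eqref{small} either to $\varrho_E(\cdot,0)$ at $x$ or to $\varrho_E(\cdot,x)$ at $0$. This gives $|\nu_{x0}|(I)\le C(1+|x|)^de^{-\gamma R/3}$. Since $|\nu_{x0}|(I)\le1$ always, Lemma \ref{two} yields (DL).

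By Lemma \ref{two} and the Borel--Cantelli lemma, the following holds almost surely. For every $x_0$ and all sufficiently large $|x|$, the sets $\Sigma_R(x_0)$ and $\Sigma_R(x)$ with $R=\lfloor|x-x_0|/3\rfloor$ are disjoint. Let $\psi$ be a solution as above, with $E\in I$ and $\psi(x_0)\ne0$. By \eqref{small}, $E\in\Sigma_R(x_0)$ for all large $R$. Hence $E\notin\Sigma_R(x)$, and $|\psi(x)|\le Be^{-\gamma|x|/10}$ for large $|x|$. In particular $\nu$-almost every $E\in I$ is an eigenvalue. This proves (AL).
\end{proof}

This completes the proof of Theorem \ref{alloy}. Theorems \ref{onsite} and \ref{green} will be complete once (UC) is verified.

\section{Verification of the unique continuation property}\label{s:uc}

In this section $u=\delta_0$ and $h=h(r)$.

\subsection{Finite range and rational hoppings}
The argument is a $d$-dimensional form of the cone property used in \cite[Section 2]{LSZ26b}. Write $QT=P$. In case (i) take $Q=1$ and $P=T$. For $\psi\in\cU_r$, the function $f=Q(H-E)\psi$ is given by
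\[
f(x)=\sum_{n\in\mathcal S}\big(P(n)+Q(n)(\omega_{x-n}-E)\big)\psi(x-n),\qquad\mathcal S=\supp P\cup\supp Q .
\]
Choose $w\in\Z^d$ such that $n\mapsto w\cdot n$ is injective on $\mathcal S$, and let $n_0$ be the point of $\mathcal S$ where it is smallest. Taking $x=y+n_0$, we obtain
\begin{equation}\label{cone}
|a_y\psi(y)|\le\|f\|_\infty+C\max\{|\psi(z)|:w\cdot z<w\cdot y\},\qquad a_y=P(n_0)+Q(n_0)(\omega_y-E).
\end{equation}

We claim that $|a_y|\ge c/h$. In case (i) the set $\mathcal S$ is symmetric and differs from $\{0\}$. So $n_0\ne0$, and $a_y=T(n_0)$ is a non-zero constant. In case (ii), $a_y$ is again a non-zero constant if $Q(n_0)=0$. Otherwise $a_y=Q(n_0)(z_y-E)$, where $z_y$ ranges over a fixed finite set of complex numbers. Choose $\delta_*$ so that all these numbers other than $E^*$ are at distance at least $2\delta_*$ from $E^*$. Then the claim holds for $E^*-\delta_*\le E\le E^*-1/h$.

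On the support of $\psi$, the function $w\cdot y$ takes at most $Cr$ values. Induction over these values in \eqref{cone} gives $1=\|\psi\|_\infty\le(Ch)^{Cr}\|f\|_\infty$. Since $\|f\|_\infty\le C\|(H-E)\psi\|_\infty$, property (UC) follows.

\subsection{Typical hoppings}
Let $T$ be as in Theorem \ref{onsite}(iii). It satisfies (H1) almost surely. Here probabilities refer to $\xi$, and constants depend on $d,T_0,\varkappa,c_*$. It is enough to treat a fixed $a$.

Let $r$ be large, and put $\tau=e^{-h^2r}$ and $\rho=\lceil6dhr\rceil$. Fix $F\subset\Lambda_{r^2}$ with $\#F\le r$, and fix $\psi\in\cU_r$ supported in $\Lambda_r\cup F$. With $e_1=(1,0,\dots,0)$, define
\[
X=\Lambda_\rho(4\rho e_1)\setminus F,\qquad\cN=\Lambda_{2\rho}(4\rho e_1).
\]
Then $\#X\ge(hr)^d$. As $\psi$ vanishes on $X$, we have $(H-E)\psi=T\psi$ on $X$ for every potential and every energy. We claim that
\begin{equation}\label{ball}
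\P\Big(\max_X|T\psi|\le2\tau\Big)\le\exp\big(-\tfrac14h^{d+2}r^{d+1}\big).
\end{equation}

The sets $\cN$ and $-\cN$ are disjoint. Condition on the $\xi_n$ with $n\notin\pm\cN$. Then $T\psi|_X$ is a fixed vector plus $Y\Xi\,\xi|_\cN$, where
\[
Y(x,n)=\psi(x-n)+\psi(x+n),\qquad\Xi=\operatorname{diag}(\varkappa e^{-c_*|n|})_{n\in\cN}\ge e^{-Chr}.
\]
Let $\psi'=\one_{\Lambda_\rho}\psi$ and $Y'(x,n)=\psi'(x-n)$. Since $\psi'(x+n)=0$ for $x\in X$ and $n\in\cN$,
\begin{equation}\label{YY}
\|Y-Y'\|\le2\|\psi-\psi'\|_1\le2re^{-6dr}\le2^{-7dr-1}.
\end{equation}
Because $X-\Lambda_\rho\subset\cN$, the matrix $Y'Y'^*$ is the compression to $X$ of the convolution with symbol $|\widehat{\psi'}|^2$. Jensen's inequality, applied to each vector of an eigenbasis of this compression, gives
\[
\log\det(Y'Y'^*)\ge\#X\int_{\mathbb T^d}\log|\widehat{\psi'}|^2 .
\]
In each variable the polynomial $\widehat{\psi'}$ has at most $3r+1$ distinct exponents, and one of its coefficients has modulus one. Applying Theorem \ref{av} in each variable in turn, we get $\int\log|\widehat{\psi'}|\ge-3dr\log2$. So the geometric mean of the $\#X$ singular values of $Y'$ is at least $2^{-3dr}$. Each of them is at most $\|\psi\|_1\le2^{dr}$. Hence at least half of them are at least $2^{-7dr}$.

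By \eqref{YY}, the matrix $B=(Y\Xi)^*Y\Xi$ has $k\ge\#X/2$ eigenvalues that are at least $e^{-Chr}$. The same is true of the real symmetric matrix $\frac12(B+\overline B)\ge\frac12B$. The event in \eqref{ball} therefore confines the projection of $\xi|_\cN$ on a real $k$-dimensional subspace to a set of diameter at most $\tau e^{Chr}$. Its probability is at most $(\tau e^{Chr})^k$, and \eqref{ball} follows.

There are at most $e^{Cr\log r}$ sets $F$. For each $F$, the elements of $\cU_r$ supported in $\Lambda_r\cup F$ contain a $(\tau/r)$-net in $\ell^\infty$ of cardinality at most $(Cr/\tau)^{2(4r)^d}\le e^{Ch^2r^{d+1}}$. Since $h\to\infty$, the sum of \eqref{ball} over all $r$, all $F$ and all points of the nets converges. So, almost surely, for large $r$ every point of every net satisfies $\max_X|T\psi|>2\tau$. Also $\sum_n|T(n)|\le r$ for large $r$. It follows that $\max_X|T\psi|>\tau$ for every $\psi\in\cU_r$. This is (UC), simultaneously for all $\mu$. The proofs of Theorems \ref{onsite} and \ref{green} are complete.

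\section{Proof of Theorem \ref{counter}: failure for generic hoppings}\label{s:counter}

Finitely supported solutions for rational hoppings, with potentials adapted to the hopping, were observed in \cite[Section 2]{LSZ26b}. We need them for a prescribed Bernoulli law, at energies close to the edge, and for a dense set of hoppings. The category argument is in the spirit of Simon \cite{Sim95}.

The space $\fB$ is a commutative Banach algebra under convolution, and its norm dominates the operator norm. Choose $c$ with $2d(e^c-1)\le\lambda/8$. Take the radius of $\cO$ at most $\lambda/8$. Take it also so small that each $\widehat T$, being even and $C^2$-close to $\widehat\Delta$, satisfies \eqref{nondeg} with its only maximum at $0$. If $T\in\cO$ and $E\ge M+\lambda/2$, then
\[
E\ge2d+3\lambda/8>\|T\|_\fB,
\]
so $E-T$ is invertible in $\fB$.

Denote the expectation in Theorem \ref{counter} by $\mathcal Q_\delta(x)$. For an integer $j>2/\lambda$, consider the set of $T\in\cO$ such that for each $\delta\ge1/j$ there is $x$ with $|x|\ge j$ and $\Phi(|x|)\mathcal Q_\delta(x)\ge j$. Let $\cO_j$ be its interior. By Baire's theorem it is enough to show that each $\cO_j$ is dense in $\cO$. Fix $T\in\cO$ and $j$.

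\subsection{A finitely supported eigenfunction}
For a large cube $B$, the top $E$ of the spectrum of $T+\lambda\one_B$ lies within $1/(4j)$ of $E^*=M+\lambda$. It is above the essential spectrum, so it has a real eigenfunction $\phi^0$. With $\mathcal K=(E-T)^{-1}\in\fB$ we have $\phi^0=\lambda\mathcal K\one_B\phi^0$. In particular $\one_B\phi^0\ne0$.

Let $\mathcal K_R$ be the truncation of the kernel $\mathcal K$ to $\Lambda_R$, where $R$ exceeds the diameter of $B$. For large $R$ it is invertible in $\fB$, and
\[
T'=E-\mathcal K_R^{-1}\longrightarrow T\quad\text{in $\fB$ as }R\to\infty .
\]
Fix $R$ so that $T'$ is as close to $T$ as we wish. The function $\phi=\lambda\mathcal K_R\one_B\phi^0$ has finite support and equals $\phi^0$ on $B$. Hence
\[
(T'+\lambda\one_B-E)\phi=0 .
\]
Normalize $\|\phi\|=1$, choose $s$ with $B\cup\supp\phi\subset\Lambda_s$, and put $\phi_n=\phi(\cdot-n)$. Let $\Omega_n$ be the event that $\omega=\lambda\one_{B+n}$ on $\Lambda_s(n)$. Its probability $\varpi>0$ does not depend on $n$. On $\Omega_n$ we have $(T'+V_\omega-E)\phi_n=0$.

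\subsection{Tunneling over an arbitrary distance}
Let $|n|>2s$, and let $W$ be the sum of the shifts by $n$ and $-n$. Choose $\epsilon>0$ so small that $\epsilon W$ is as small in $\fB$ as we wish, and $\epsilon\le1/(40j)$. Let $\tilde T\in\cO$ be any kernel with
\begin{equation}\label{nbhd}
\|\tilde T-T'-\epsilon W\|_\fB<\epsilon/10 .
\end{equation}
We may assume that $\|\tilde T-T\|_\fB\le1/(4j)$. Put $\tilde H=\tilde T+V_\omega$ and $A=\tilde H-E$, and let $\tilde E^*$ be the edge of $\tilde H$. The translates of $\phi$ by multiples of $n$ are orthonormal. So on the event $\Omega_0\cap\Omega_n$, which has probability $\varpi^2$,
\[
\|A\phi_0\|\le2\epsilon,\qquad\|A\phi_n\|\le2\epsilon,\qquad|\langle\phi_n,A\phi_0\rangle|\ge\tfrac9{10}\epsilon .
\]

Let $\delta\ge1/j$ and $t=1/(10\epsilon)$. Define $f(z)=e^{-itz}$ for $z\ge\tilde E^*-\delta-E$, and $f(z)=0$ otherwise. The cut-off lies below $-1/(2j)\le-2/t$. Therefore $|f(z)-1+itz|\le t^2z^2$ for all real $z$. By the spectral theorem, on $\Omega_0\cap\Omega_n$,
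\[
\big|\langle\phi_n,e^{-it\tilde H}\one_{[\tilde E^*-\delta,\tilde E^*]}(\tilde H)\phi_0\rangle\big|=|\langle\phi_n,f(A)\phi_0\rangle|\ge\tfrac9{10}t\epsilon-4t^2\epsilon^2=\tfrac1{20}.
\]
Expand $\phi_0$ and $\phi_n$ in the standard basis, take expectations and use translation invariance. We find $x\in\Lambda_{2s}(n)$ such that, for the hopping $\tilde T$,
\[
\mathcal Q_\delta(x)\ge\frac{\varpi^2}{20\|\phi\|_1^2}.
\]
The right side does not depend on $n$ or $\epsilon$. Choose $n$ so large that $|n|-2s\ge j$ and $\Phi(|n|-2s)\ge20j\|\phi\|_1^2/\varpi^2$, and then choose $\epsilon$. The open ball \eqref{nbhd} then lies in $\cO_j$, and it is as close to $T$ as we wish. \qed

\appendix
\section{Two quoted inequalities}\label{s:app}

\begin{thm}[{\cite[Theorem 1.3]{Tro12}}]\label{tropp}
Let $X_k$ be finitely many independent, centered, self-adjoint $N\times N$ random matrices. Suppose that $X_k^2\le B_k$ almost surely, where the $B_k$ are deterministic. Then, for $t\ge0$,
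\[
\P\Big(\lambda_{\max}\Big(\sum_kX_k\Big)\ge t\Big)\le N\exp\Big(-\frac{t^2}{8\|\sum_kB_k\|}\Big).
\]
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{AV19}}]\label{av}
Let $f(\theta)=\sum_{k=0}^Nc_ke^{2\pi im_k\theta}$ be not identically zero, with integers $m_0<\dots<m_N$. Then, for each $k$,
\[
|c_k|\le\binom Nk\exp\int_0^1\log|f(\theta)|\,d\theta .
\]
\end{thm}

\end{document}
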